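\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ur}{ur}

\title{Degrees of unirulings of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
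\maketitle

\begin{abstract}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d\ge 6$ and of any dimension $n\ge3$. We prove that the degree of every uniruling of $X$, and hence of every unirational parametrization, is divisible by each positive integer smaller than $d$. The earlier divisibility theorems of Koll\'ar, Chatzistamatiou--Levine and Schreieder require the dimension to be bounded in terms of $d$. When $n$ is large, it follows that a prime divides the degrees of all unirulings of $X$ if and only if it is smaller than $d$. The proof combines a degeneration to a fibration over an elliptic curve with an induction on twisted cyclic covers. It works in every characteristic.
\end{abstract}

\section{Introduction}

A \emph{uniruling} of an $n$-dimensional variety $X$ is a dominant rational map $Y\times\PP^1\dashrightarrow X$ with $\dim Y=n-1$. Unirational parametrizations $\PP^n\dashrightarrow X$ are a special case. We write $\ur(X)$ for the greatest common divisor of the degrees of all unirulings of $X$, with $\ur(X)=0$ if there are none. For a very general hypersurface $X_d\subset\PP^{n+1}$ of degree $d\le n$, the lines on $X_d$ show that $\ur(X_d)$ divides $d!$. We are concerned with the opposite question: which integers divide $\ur(X_d)$?

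The first answer is due to Koll\'ar \cite{Kol95}. Using differential forms on inseparable cyclic covers, he proved over $\mathbb C$ that a prime $p$ divides $\ur(X_d)$ as soon as
\begin{equation}\label{eq:kollar}
d\ge p\left\lceil\frac{n+3}{p+1}\right\rceil .
\end{equation}
Later work went through the torsion order of $X_d$. This is the least multiple of the diagonal that admits a decomposition, and it divides the degree of every unirational parametrization. Building on Voisin \cite{Voi15} and Totaro \cite{Tot16}, Chatzistamatiou--Levine \cite{CL17} proved an analogue of \eqref{eq:kollar} for the torsion order and for prime powers. Schreieder \cite{Sch21} then showed that, for $d\geq4$, the torsion order of a very general complex Fano hypersurface is divisible by every integer
\begin{equation}\label{eq:schreieder}
m\le d-\log_2 n ,
\end{equation}
and Lange--Schreieder \cite{LS25} enlarged the range of dimensions further.

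For fixed $d$ all these conditions become empty as $n$ grows. Yet it is in large dimension that smooth complex hypersurfaces are known to be unirational \cite{HMP98}. The first results that hold in every dimension are very recent. By Hotchkiss \cite{Hot26} for $d\ge5$, and by B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} for $d\geq 4$, the torsion order is even, in characteristic different from $2$. Their constructions rest on quadratic forms and concern only the prime $2$.

We show that for degrees of unirulings the term $\log_2n$ in \eqref{eq:schreieder} can be replaced by $1$. Throughout, $k$ is an uncountable algebraically closed field of any characteristic. \emph{Very general} means that the coefficients of an equation are algebraically independent over the prime field.

\begin{theorem}\label{thm:main}
Let $X_d\subset\PP^{n+1}_k$ be a very general hypersurface of degree $d\ge6$ and dimension $n\ge3$. Then the degree of every uniruling of $X_d$ is divisible by every positive integer
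\begin{equation}\label{eq:new}
m\le d-1 .
\end{equation}
In particular, the degree of every dominant rational map $\PP^n\dashrightarrow X_d$ is a multiple of $\lcm(1,2,\dots,d-1)$.
\end{theorem}

Thus a unirational parametrization of $X_d$ has degree at least $e^{(1+o(1))d}$, however large $n$ may be. The case $m=2$ shows that $X_d$ is not ruled. The proof also shows that $X_d$ is not $p$-retract rational for any prime $p<d$, see Remark \ref{rem:retract}.

The bound \eqref{eq:new} cannot be replaced by $m\le d$. In fact it determines the prime divisors of $\ur(X_d)$ in large dimension.

\begin{theorem}\label{thm:sharp}
Let $X_d\subset\PP^{n+1}_k$ be a very general hypersurface of degree $d\ge6$, and assume that $d(n+2-d)\ge\binom{2d-1}{d}$. Then
\[
\lcm(1,2,\dots,d-1)\ \big|\ \ur(X_d)\ \big|\ (d-1)!\,.
\]
In particular, a prime $p$ divides the degrees of all unirulings of $X_d$ if and only if $p<d$.
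\end{theorem}

The main point of the proof is that a certain obstruction modulo $m$ passes from a hypersurface $\{f=0\}$ to the twisted cyclic cover $\{sy^m=f\}$, where $s$ is a new transcendental constant. Adding a variable at the price of a new constant is a known way to produce irrational varieties over non-closed fields, see \cite{CL17,CT18}. Our obstruction survives the removal of any divisor, so we may use the last variable as a coefficient in the next step. This leads to the equations
\[
G(u,w)+xy_1^m+y_1y_2^m+\dots+y_{r-1}y_r^m=0 ,
\]
where $G$ defines an elliptic curve and rescaling has absorbed all the new constants into the single constant $x$. We then make $x$ a function on an elliptic curve, so that it is constant along rational curves. The resulting variety is reached by a degeneration of Mori's type \cite{Mor75,Kol95}. Since we specialize chains of rational curves, as in \cite{FL26}, and not arbitrary rational equivalences, the argument gives no bound for the torsion order. It also leaves open the degrees $d\le5$ and the exact exponent of each prime in $\ur(X_d)$.

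\section{An obstruction to unirulings}\label{sec:obstruction}

A variety is an integral separated scheme of finite type over a field. For a variety $V$ over $K$ we write $\delta_V\in V(K(V))$ for the tautological point. A point with values in a field extension of $K$ is called \emph{generic} if its image in $V$ is the generic point. We use the specialization homomorphism on Chow groups of a scheme of finite type over a discrete valuation ring, which needs no properness assumption \cite[\S20.3]{Ful98}.

\begin{definition}\label{def:essential}
Let $m\ge1$. A variety $V$ over $K$ is \emph{$m$-essential} if, for every non-empty open $U\subset V$, the class of $\delta_V$ has order $m$ in $\CH_0(U_{K(V)})/m$.
\end{definition}

It suffices to check this on small open sets, so the property depends only on the extension $K(V)/K$. It is a variant modulo $m$ of the torsion order of highest level in \cite{CL17} and of Voisin's essential $\CH_0$-dimension \cite{Voi17}.

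Let $X$ be a proper $K$-scheme and $L/K$ a field extension. Recall that $R$-equivalence on $X(L)$ is generated by the relations $c(0)\sim c(\infty)$, where $c:\PP^1_L\to X$ is a $K$-morphism.

\begin{definition}\label{def:dislodge}
Let $X$ be a proper variety over $K$. A finite extension $L/K(X)$ \emph{dislodges} $X$ if $\delta_X\in X(L)$ is $R$-equivalent to a point of $X(L)$ that is not generic.
\end{definition}

Unirulings give such extensions, see Lemma \ref{lem:dislodge}. The aim of this section is to prove two propositions. The first produces $m$-essential varieties, and the second turns them into an obstruction over an algebraically closed field.

\begin{proposition}\label{prop:cover}
Let $K$ be a field and $N\ge2$. Let $f\in K(x_1,\dots,x_N)$ vanish to order one along a prime divisor $D\subset\Aff^N_K$. Let $s$ be transcendental over $K$, and let $Y$ be a variety over $K(s)$ with function field
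\[
K(s)(x_1,\dots,x_N)[y]/(sy^m-f).
\]
If $D$ is $m$-essential over $K$, then $Y$ is $m$-essential over $K(s)$.
\end{proposition}

\begin{proposition}\label{prop:criterion}
Let $R=k[t]_{(t)}$ and let $\cU$ be a flat quasi-projective $R$-scheme with geometrically integral fibres. Assume that the special fibre $U$ has a dominant morphism to a smooth projective curve $B$ of positive genus, whose generic fibre $V$ is $m$-essential over $k(B)$. Let $X$ be a proper variety over $\overline{k(t)}$ that is birational to the geometric generic fibre of $\cU$. Then every extension that dislodges $X$ has degree divisible by $m$.
\end{proposition}

We start with a specialization map for twisted cyclic covers. Let $\cO$ be an excellent discrete valuation ring containing a field $K$, with uniformizer $\pi$, fraction field $F$ and residue field $\kappa$. Let $A\subset\Aff^N_K$ be open, where $N\ge2$, and let $f\neq0$ be a regular function on $A$ with zero scheme $D$. Consider the finite morphism
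\begin{equation}\label{eq:W}
q:\ W=\{\pi z^m=f\}\longrightarrow A_F,\qquad W\subset A_F\times\Aff^1 .
\end{equation}
For a closed point $P\in A_F$ with closure $\overline P\subset A_\cO$, let $\spe(P)$ be the divisor of $\pi$ on $\overline P$. This is a zero-cycle on $A_\kappa$, possibly zero, and we extend $\spe$ linearly. For a zero-cycle $\alpha$ on $W$, let $\rho(\alpha)$ be the part of $\spe(q_*\alpha)$ that is supported on $D_\kappa$.

\begin{lemma}\label{lem:residue}
The map $\rho$ induces a homomorphism $\CH_0(W)/m\to\CH_0(D_\kappa)/m$.
\end{lemma}

\begin{proof}
Let $C\subset W$ be an integral curve, $\varphi\in F(C)^*$ and $\alpha=\dv_C(\varphi)$. We must show that $\rho(\alpha)=0$ in $\CH_0(D_\kappa)/m$. Let $S$ be the normalization in $F(C)$ of the closure of $q(C)$ in $A_\cO$. The morphism $\nu:S\to A_\cO$ is finite, because $\cO$ is excellent. The generic fibre of $S$ is the normalization of $C$, and its special fibre is a possibly empty union of integral curves $\Gamma_i$. Put $a_i=\ord_{\Gamma_i}\varphi$ and $b_i=\ord_{\Gamma_i}\pi$.

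On a two-dimensional normal Noetherian local domain, the orders of the tame symbols of two rational functions along the primes of height one add up to zero \cite[Tag 0EAX]{Stacks}. We apply this to $\varphi$ and $\pi$ at the closed points of $S_\kappa$. Along a horizontal prime divisor $Z$ the tame symbol is $\pi^{-\ord_Z\varphi}$, and along $\Gamma_i$ it is $\pm\varphi^{b_i}/\pi^{a_i}$. Pushing forward by $\nu$ gives an equality of zero-cycles on $A_\kappa$,
\begin{equation}\label{eq:tame}
\spe(q_*\alpha)=\sum_i\nu_*\dv_{\Gamma_i}\big(\varphi^{b_i}/\pi^{a_i}\big).
\end{equation}

If $\nu(\Gamma_i)\subset D_\kappa$, the $i$-th term of \eqref{eq:tame} is rationally equivalent to zero on $D_\kappa$. Otherwise $f$ is a unit at the generic point of $\Gamma_i$. The relation $\pi z^m=f$ then gives $b_i=mc_i$ with $c_i=-\ord_{\Gamma_i}z$, and
\[
\varphi^{b_i}/\pi^{a_i}=\big(\varphi^{c_i}z^{a_i}\big)^m\,f^{-a_i}.
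\]
The function $\varphi^{c_i}z^{a_i}$ has order zero along $\Gamma_i$. So the $i$-th term of \eqref{eq:tame} is the sum of $m$ times a zero-cycle and of $-a_i\,\nu_*\dv_{\Gamma_i}(f)$. The first summand stays divisible by $m$ when we discard the points outside $D_\kappa$. The second is supported on $D_\kappa$. It represents the image of $-a_i\nu_*[\Gamma_i]$ under the Gysin map $\CH_1(A_\kappa)\to\CH_0(D_\kappa)$ of \cite[\S2.6]{Ful98}. But $\CH_1(A_\kappa)=0$, since $A$ is open in an affine space of dimension at least two.
\end{proof}

To deduce Proposition \ref{prop:cover}, we first descend a relation from the function field of the cover to the purely transcendental field $K(x_1,\dots,x_N)$. Over that field the error terms are constant and can be removed.

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Write $x=(x_1,\dots,x_N)$. Choose an open $A\subset\Aff^N_K$ that meets $D$, and on which $f$ is regular with zero scheme $D\cap A$. We will shrink $A$ twice, keeping these properties, and we always write $D$ for $D\cap A$. We may take $Y=\{sy^m=f\}\subset A_{K(s)}\times\Aff^1$. Let $E$ be its function field. Suppose that
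\begin{equation}\label{eq:relation}
e\,\delta_Y=0\quad\text{in }\CH_0(U_E)/m
\end{equation}
for an integer $e$ and a non-empty open $U\subset Y$. We must prove that $m$ divides $e$.

As $Y$ is finite over $A_{K(s)}$, we may shrink $U$ so that $U=\{h(x,s)\neq0\}$ for a non-zero polynomial $h\in K[x,s]$. Dividing by a power of $s$, we may assume that $h(x,0)\ne0$. After shrinking $A$, the polynomial $h(x,0)$ has no zero on $A\setminus D$.

Write $\delta_Y=(\xi,\eta)$, and put $F=K(\xi)$ and $\pi=f(\xi)$. Then $E=F(\eta)$ is purely transcendental over $F$, and $s=\pi\eta^{-m}$. Let $\cO\subset F$ be the local ring of $A$ at the generic point of $D$. It has uniformizer $\pi$ and residue field $\kappa=K(D)$. Let $W$ be the $F$-scheme \eqref{eq:W}, and let $P=(\xi,1)\in W(F)$. The substitution $y=\eta z$ identifies $Y_E$ with $W_E$ and $\delta_Y$ with $P_E$. It identifies $U_E$ with the open set
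\[
\{h(x,\pi\eta^{-m})\ne0\}\subset W_E .
\]
The same inequality defines an open subscheme of $W$ over the discrete valuation ring $F[\eta^{-1}]_{(\eta^{-1})}$. This subscheme contains the constant section $P$, and its special fibre contains $W\setminus\{f=0\}$. Specializing \eqref{eq:relation}, we obtain
\[
e\,[P]=0\quad\text{in }\CH_0(W\setminus\{f=0\})/m .
\]

The closed subset $\{f=0\}$ of $W$ is $D_F\times\{0\}$. By the localization sequence, the class of $e[P]$ in $\CH_0(W)/m$ is the image of a class in $\CH_0(D_F)$. Since $F/K$ is purely transcendental, the map $\CH_0(D)\to\CH_0(D_F)$ is surjective by homotopy invariance and localization. So our class comes from a zero-cycle on $D$ defined over $K$. Remove the support of this cycle from $A$. Then $D$ remains non-empty, because $\dim D\ge1$, and now $e[P]=0$ in $\CH_0(W)/m$.

Finally, $q(P)$ extends to the tautological section of $A_\cO$, so $\rho(P)=\delta_D$. Lemma \ref{lem:residue} gives $e\,\delta_D=0$ in $\CH_0(D_{K(D)})/m$. As $D$ is $m$-essential, $m$ divides $e$.
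\end{proof}

We will also need to change the ground field.

\begin{lemma}\label{lem:basechange}
Let $V$ be a geometrically integral variety over $K$.
\begin{enumerate}
\item[(a)] If $V_{K'}$ is $m$-essential for some extension $K'/K$, then so is $V$.
\item[(b)] If $V$ is $m$-essential, then so is $V_{K((\pi))}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), pull back a relation from $U_{K(V)}$ to $U_{K'(V)}$. For (b), let $U\subset V_{K((\pi))}$ be open and non-empty. Let $\cU\subset V_{K[[\pi]]}$ be the complement of the closure of $V_{K((\pi))}\setminus U$. The local ring $\cO$ of $V_{K[[\pi]]}$ at the generic point of the special fibre is a discrete valuation ring, so this point lies in $\cU$. Hence the special fibre $U_0\subset V$ of $\cU$ is non-empty, and $\cU_\cO\to\Spec\cO$ has a tautological section. Specialization over $\cO$ maps $\delta_U$ to $\delta_V\in\CH_0((U_0)_{K(V)})$, which has order $m$ modulo $m$.
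\end{proof}

We now turn to Proposition \ref{prop:criterion}.

\begin{lemma}\label{lem:dislodge}
Let $X$ be a proper variety over $K$.
\begin{enumerate}
\item[(a)] If $Y\times\PP^1\dashrightarrow X$ is a uniruling, then $K(Y\times\PP^1)$ dislodges $X$.
\item[(b)] If $L$ dislodges $X$, then it dislodges every proper variety $X'$ with the same function field.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The uniruling induces a morphism $c:\PP^1_{K(Y)}\to X$. Over $L=K(Y)(\lambda)$ it joins $c(\lambda)=\delta_X$ to $c(\infty)$. The latter point is defined over $K(Y)$, whose transcendence degree is less than $\dim X$, so it is not generic.

(b) Choose points $P_0=\delta_X,P_1,\dots,P_r$ in $X(L)$, of which only $P_r$ is not generic, and morphisms $c_i:\PP^1_L\to X$ with $c_i(0)=P_{i-1}$ and $c_i(\infty)=P_i$. Each $c_i$ passes through the generic point, so it induces a morphism $c_i':\PP^1_L\to X'$. At any point of $\PP^1(L)$, the value of $c_i'$ is generic if and only if the value of $c_i$ is, and then the two values agree. So the $c_i'$ form the required chain.
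\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Let $\cX$ be the closure of $\cU$ in a projective space over $R$. By Lemma \ref{lem:dislodge}(b) we may assume that $X$ is the geometric generic fibre of $\cX$. An extension of degree $e$ that dislodges $X$ descends to a finite extension of $k(t)$, together with a chain of rational curves as in Definition \ref{def:dislodge}. Replace $R$ by a local ring of its normalization in this extension, which does not change the special fibre $\cX_0$. We then have an extension $L$ of degree $e$ of the function field of $\cX$, and an $R$-equivalence between the tautological $L$-point of the generic fibre and a non-generic $L$-point $P$.

Let $\zeta$ be the generic point of $U$. The ring $\cO_{\cX,\zeta}$ is an excellent discrete valuation ring with residue field $k(U)$. Its integral closure in $L$ is finite, so $e=\sum_je_jf_j$, where the $e_j$ and $f_j$ are the ramification indices and residue degrees of the extensions of the valuation to $L$. It is enough to show that $m$ divides each $f_j$. So fix one such extension, with valuation ring $\cO'$ and residue field $\kappa$.

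For a proper scheme over a discrete valuation ring, the reductions of $R$-equivalent points are $R$-equivalent on the special fibre; see \cite{Kol04}, or \cite[Lem.~2.8]{FL26} for a short proof. We apply this over $\cO'$. The tautological point reduces to $\delta_U\in\cX_0(\kappa)$. The reduction of $P$ does not lie over $\zeta$: otherwise $P$ would come from a local homomorphism of $R$-algebras $\cO_{\cX,\zeta}\to\cO'$, which is necessarily injective, and $P$ would be generic. Hence there are points $Q_0=\delta_U,Q_1,\dots,Q_r$ in $\cX_0(\kappa)$, of which only $Q_r$ does not lie over $\zeta$, and morphisms $c_i:\PP^1_\kappa\to\cX_0$ with $c_i(0)=Q_{i-1}$ and $c_i(\infty)=Q_i$.

Choose a non-empty open $U^\circ\subset U$ that does not contain the image of $Q_r$, and let $V^\circ\subset V$ be the generic fibre of $U^\circ\to B$. The open set $C_i=c_i^{-1}(U^\circ)\subset\PP^1_\kappa$ contains $0$, and it contains $\infty$ if and only if $i<r$. The induced morphism $C_i\to B_\kappa$ is constant, since $B$ has positive genus. By induction on $i$, its value is the point $b\in B(\kappa)$ given by $k(B)\subset k(U)\subset\kappa$. The proper morphism $C_i\to U^\circ\times_k\kappa$ therefore factors through the fibre over $b$, which is $V^\circ\times_{k(B)}\kappa$.

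Push forward the divisor of the coordinate function of $\PP^1$ from each $C_i$. In $\CH_0(V^\circ\times_{k(B)}\kappa)$ we find
\[
\delta_V=[Q_0]=\dots=[Q_{r-1}]=0 .
\]
The function field of $V$ is $k(U)$. Pushing forward along $\kappa/k(U)$ gives $[\kappa:k(U)]\,\delta_V=0$ in $\CH_0(V^\circ_{k(U)})$. As $V$ is $m$-essential, $m$ divides $[\kappa:k(U)]$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:sharp}}

We first construct the special fibre of our degeneration. Put
\[
G(x,v)=v^2+v-x^3\quad\text{if }\operatorname{char}k\ne3,\qquad
G(x,v)=v^2+v-x^3+x\quad\text{if }\operatorname{char}k=3 .
\]
The projective closure $B$ of $\{G=0\}$ is an elliptic curve, and $x$ is a local parameter at its point $(0,0)$. Fix $m\ge2$. For $r\ge1$ let
\[
\Psi_r(x;u,w,y_1,\dots,y_r)=G(u,w)+xy_1^m+y_1y_2^m+\dots+y_{r-1}y_r^m ,
\]
and let $V_r\subset\Aff^{r+2}_{k(x)}$ be the hypersurface $\Psi_r=0$ in the variables $u,w,y_1,\dots,y_r$. A polynomial $G(u,w)+c$ is irreducible over any field containing $c$, and $\Psi_r$ is monic in $w$. So $V_r$ is geometrically integral.

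\begin{lemma}\label{lem:chain}
For every $r\ge1$, the variety $V_r\times_{k(x)}k(B)$ is $m$-essential over $k(B)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the curve $B$ is $m$-essential over $k$.} Let $E=k(B)$. The Albanese map induces a homomorphism
\[
\CH_0(B_E)\longrightarrow B(E)/B(k)=\End(B).
\]
It kills the $k$-points, so it factors through $\CH_0(U_E)$ for every non-empty open $U\subset B$. It sends $\delta_B$ to the identity. If $e\cdot\mathrm{id}=m\psi$ in $\End(B)$, then $e^2=m^2\deg\psi$, so $m$ divides $e$.

\emph{Step 2: $V_r$ is $m$-essential over $k(x)$.} For $r=1$ this follows from Step 1 and Proposition \ref{prop:cover}, with $K=k$, $f=-G(u,w)$ and $s=x$. Assume it holds for $r$. Apply Proposition \ref{prop:cover} with $K=k(x)$, $D=V_r$ and $f=-\Psi_r/y_r$. It shows that the hypersurface
\begin{equation}\label{eq:twisted}
\Psi_r(x;u,w,y_1,\dots,y_r)+s\,y_ry_{r+1}^m=0
\end{equation}
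is $m$-essential over $k(x,s)$. For $1\le i\le r$ replace $y_i$ by $s^{a_i}y_i$, where $a_i=-(-m)^{r-i}$. We have $1+a_r=0$, and $a_{i-1}+ma_i=0$ for $2\le i\le r$. So \eqref{eq:twisted} becomes
\[
\Psi_{r+1}\big(xs^{(-m)^r};u,w,y_1,\dots,y_{r+1}\big)=0 .
\]
This is the base change of $V_{r+1}$ along the embedding $k(x)\to k(x,s)$, $x\mapsto xs^{(-m)^r}$. By Lemma \ref{lem:basechange}(a), $V_{r+1}$ is $m$-essential.

\emph{Step 3: passage to $k(B)$.} Expansion at $(0,0)$ embeds $k(B)$ into $k((x))$ over $k(x)$. Compose this with the continuous embedding
\[
k((x))\longrightarrow k(x)((\pi)),\qquad x\longmapsto x\pi^{m^r}.
\]
The base change of $V_r\times_{k(x)}k(B)$ along the composite has the equation $\Psi_r(x\pi^{m^r};u,w,y)=0$. Replace $y_i$ by $\pi^{b_i}y_i$, where $b_i=(-1)^im^{r-i}$. The equation becomes $\Psi_r(x;u,w,y)=0$. This variety is $m$-essential over $k(x)((\pi))$, by Step 2 and Lemma \ref{lem:basechange}(b). Lemma \ref{lem:basechange}(a) now gives the claim.
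\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $2\le m\le d-1$ and $r=n-2$. By Lemma \ref{lem:dislodge}(a), it suffices to prove:
\begin{equation}\label{eq:strong}
\text{every extension that dislodges $X_d$ has degree divisible by $m$.}
\end{equation}
Let $H\in k[x,v,u,y_1,\dots,y_r]$ be a polynomial of degree $d$ in which the coefficients of all monomials of degree at most $d$ are algebraically independent over the prime field. Over $R=k[t]_{(t)}$, consider the scheme $\cU\subset\Aff^{r+4}_R$ with coordinates $x,v,u,w,y_1,\dots,y_r$ and equations
\begin{equation}\label{eq:family}
G(x,v)=tw,\qquad \Psi_r(x;u,w,y)+tH(x,v,u,y)=0 .
\end{equation}

The special fibre is $U=\{G(x,v)=\Psi_r=0\}$. It is flat over the affine curve $\{G(x,v)=0\}\subset B$, because $\Psi_r$ is monic in $w$, and its generic fibre is $V_r\times_{k(x)}k(B)$. So $U$ is integral of dimension $r+2=n$. The two equations \eqref{eq:family} thus restrict to a regular sequence modulo $t$, and $\cU$ is flat over $R$.

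On the generic fibre we can eliminate $w$. We obtain the hypersurface in $\Aff^{n+1}_{k(t)}$ defined by
\[
\Phi=\Psi_r\big(x;u,t^{-1}G(x,v),y\big)+tH(x,v,u,y).
\]
The first summand has degree $\max(6,m+1)\le d$, and its coefficients lie in the field generated by $t$ over the prime field. Hence $\Phi$ has degree $d$, and its coefficients are algebraically independent over the prime field. In particular, the generic fibre of $\cU$ is geometrically integral. Let $X\subset\PP^{n+1}$ be its projective closure over $\overline{k(t)}$. By Lemma \ref{lem:chain} and Proposition \ref{prop:criterion}, every extension that dislodges $X$ has degree divisible by $m$.

The fields $\overline{k(t)}$ and $k$ are algebraically closed of the same infinite transcendence degree over the prime field. So there is an isomorphism between them that carries the coefficients of $\Phi$ to those of an equation of $X_d$. This proves \eqref{eq:strong}.
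\end{proof}

\begin{remark}\label{rem:retract}
Statement \eqref{eq:strong} implies that $\lcm(1,\dots,d-1)$ divides the index of $R$-triviality $I_R(X_d)$ of Fiammengo--L\"uders \cite[Def.~2.10]{FL26}. It also implies that $X_d$ is not $p$-retract rational, in the sense of Merkurjev \cite{Mer20}, for any prime $p<d$. Indeed, suppose that $L/k(X_d)$ is finite and that $\delta_{X_d}\in X_d(L)$ lifts along a morphism $O\to X_d$, where $O$ is open in a projective space. Joining the lift to a $k$-point of $O$ by a line shows that $L$ dislodges $X_d$. So $p$ divides $[L:k(X_d)]$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Theorem \ref{thm:main}, it remains to show that $\ur(X_d)$ divides $(d-1)!$. Consider the triples $(X,\Lambda,P)$, where $X=\{\Phi=0\}\subset\PP^{n+1}$ has degree $d$, $\Lambda\subset X$ is a linear space of dimension $d-1$, and $P\in X\setminus\Lambda$. They form an irreducible variety. For $d\ge3$, a general hypersurface of degree $d$ in $\PP^{n+1}$ contains a linear space of dimension $l$ whenever $(l+1)(n+1-l)\ge\binom{l+d}{d}$ \cite[Thm.~2.1]{DM98}. For $l=d-1$ this is our hypothesis, so the variety of triples dominates the space of hypersurfaces.

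Represent $P$ by a vector, and let $z$ range over the affine cone over $\Lambda$. Then
\[
\Phi(P+z)=\Phi_1(z)+\dots+\Phi_{d-1}(z),
\]
with $\Phi_j$ homogeneous of degree $j$. The line through $P$ and $[z]$ lies on $X$ if and only if all the $\Phi_j(z)$ vanish. When $\Lambda$ and $P$ are fixed and $X$ varies, the forms $\Phi_j$ are arbitrary. So for a general triple they cut out a finite subscheme of $\Lambda$. Consequently $X_d$ contains a linear space $\Lambda$ for which this holds when $P$ is the generic point of $X_d$. We obtain a finite $k(X_d)$-scheme $\Sigma$, of degree $(d-1)!$ by B\'ezout's theorem.

Let $T$ be the reduced scheme of lines on $X_d$ that meet $\Lambda$ in exactly one point, and let $\mathcal L\to T$ be the universal line. The generic fibre of $\mathcal L\to X_d$ has the same field-valued points as $\Sigma$. Hence the residue fields of $\Sigma$ are the function fields of the components of $\mathcal L$ that dominate $X_d$. Each of these components is a Zariski locally trivial $\PP^1$-bundle, so it is a uniruling of $X_d$. Therefore $\ur(X_d)$ divides the degree of every point of $\Sigma$, and so it divides $(d-1)!$.
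\end{proof}

\end{document}
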